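\documentclass[10pt,a4paper]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}

\newenvironment{proof*}{\smallskip\par\noindent\emph{Proof. }\ignorespaces}{\hfill$\Box$\smallskip\par\ignorespaces}
\newcommand{\ms}[1]{\left\langle\!\!\left\langle #1\right\rangle\!\!\right\rangle}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\sech}{sech}

\title{\textbf{Static traversable wormholes in the semi-classical Einstein-Maxwell-Klein-Gordon system}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the four-dimensional semi-classical Einstein equation has exact solutions which are static, asymptotically flat, traversable wormholes. The matter consists of a classical magnetic field and one massless, conformally coupled scalar quantum field in its ground state. The renormalised stress tensor is not approximated. Space is $\mathbb{RP}^3$ with a point removed, and the magnetic field is twisted by charge conjugation along the non-contractible loop.

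For fixed renormalisation constants in an open range we find a solution for every sufficiently large throat radius $r_0$. It is smooth, globally hyperbolic and geodesically complete, and the $j$-th derivatives of its curvature are $O(r_0^{-2-j})$. Its mass is asymptotic to $r_0/G_N$ and light crosses it in a time asymptotic to $32\pi r_0^3/G_N$. Topological censorship therefore fails for the semi-classical Einstein equation at arbitrarily small curvature.
\end{abstract}

\section{Introduction}

In semi-classical gravity a classical spacetime is curved by the expected stress tensor of quantum matter. In the presence of a classical Maxwell field $\mathcal{F}$, and without a cosmological constant, the field equation is\footnote{We set $c=\hbar=1$ and fix a unit of length.}
\begin{equation}\label{SCE}
\frac{1}{\kappa}G_{ab}=\mathcal{F}_{ac}\mathcal{F}_b{}^c-\frac14g_{ab}\mathcal{F}_{cd}\mathcal{F}^{cd}+\langle T^{\mathrm{ren}}_{ab}\rangle_{\omega}\,,
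\end{equation}
where $\kappa=8\pi G_N$ and $\omega$ is the state of the quantum field.

Quantum fields can have negative energy densities, and Morris, Thorne and Yurtsever \cite{MTY} asked whether these can keep a wormhole open. Matter satisfying the null energy condition cannot do so. For such matter the topological censorship theorem \cite{FSW} states that in a globally hyperbolic, asymptotically flat spacetime every causal curve from infinity to infinity can be deformed into the asymptotic region. Following \cite{FGM} we speak of a traversable wormhole when this conclusion fails. To decide the question within the theory one must solve (\ref{SCE}), at curvatures far below the Planck scale. This is difficult, because the right-hand side is a non-local functional of the metric which contains more derivatives than the left-hand side. Moreover, negative energies are severely constrained \cite{FR,FW}.

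Hochberg, Popov and Sushkov \cite{HPS} found wormholes numerically, using the local approximation to the stress tensor of \cite{AHS}. Their solutions are not asymptotically flat (cf.~\cite{ABCG}). The wormholes of \cite{GJW,MQ} rely on a coupling between two anti-de Sitter boundaries. The works closest to ours are \cite{MMP} and \cite{FGM}. Maldacena, Milekhin and Popov \cite{MMP} joined two nearly extremal magnetic black holes by an $AdS_2\times\mathbb{S}^2$ throat, supported by the Casimir energy of charged fermions. They keep the lowest Landau level and match approximate solutions in overlapping regions. In flat space their two mouths attract and eventually merge. Fu, Grado-White and Marolf \cite{FGM} showed to first order in perturbation theory that $\mathbb{Z}_2$ quotients of black holes can become traversable for a finite time. They suggested that a non-perturbative treatment of the extremal limit would produce a wormhole which stays open forever. The rigorous work on the semi-classical Einstein equation that we know of concerns other situations, such as cosmological spacetimes \cite{PS,MPS}, homogeneous static spacetimes \cite{Sanders,JA} and perturbations of Minkowski space \cite{GMMPS}. To our knowledge, no asymptotically flat wormhole has been proved to solve it.

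In this paper we give such a proof. We consider
\begin{equation}\label{metric}
\tilde{M}=\mathbb{R}\times\mathbb{R}\times\mathbb{S}^2\,,\qquad g=-\frac{F(x)^2}{r(x)^2}\dd t^2+r(x)^2(\dd x^2+h)\,,\qquad \mathcal{F}=q\,\mathrm{dvol}_h\,,
\end{equation}
where $h$ is the round metric, $r$ and $F$ are even and $q$ is constant. Our spacetime is the quotient
\[
M=\tilde{M}/J\simeq\mathbb{R}\times(\mathbb{RP}^3\setminus\{\mathrm{point}\})\,,\qquad J(t,x,\Omega)=(t,-x,-\Omega)\,.
\]
It has a single end: a light ray which enters the wormhole comes out on the antipodal side of the same mouth. The field $\mathcal{F}$ solves Maxwell's equations and changes sign under $J$. On $M$ it is therefore a Maxwell field twisted by charge conjugation, as for the charged geons of \cite{LMM}. The quantum field is a neutral, untwisted scalar field with $(-\Box+\frac16R)\phi=0$, in its ground state.

For the stress tensor of the throat we use a formula from Sanders' analysis of Einstein's static universe \cite{Sanders}. He writes a symmetric two-point distribution as the ground state plus a symmetric bisolution, whose whole effect on the field equation is captured by two numbers. The throat $AdS_2\times\mathbb{S}^2$ is conformal to Einstein's static universe with two poles removed, and $J$ becomes the antipodal map. The ground state of the quotient has a decomposition of the same kind, but its bisolution escapes the positivity condition found in \cite{Sanders}. The result is a single negative number, which makes the throat flare out. The geometric mechanism is that of \cite{MMP,FGM}. Our main task is to control the full stress tensor of an unknown metric, uniformly along a very long throat and out to infinity. We isolate its logarithmic top order part and invert it, a strategy used in cosmology in \cite{MPS}.

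Section \ref{Sec_Ground} describes the ground state and its modes, and Section \ref{Sec_Stress} determines the structure of its stress tensor. The exactly symmetric throat is treated in Section \ref{Sec_Throat}. Section \ref{Sec_SCE} contains the existence result, Theorem \ref{Thm_main}. In Section \ref{Sec_Prop} we show that the solutions are complete, asymptotically flat, weakly curved and traversable (Theorem \ref{Thm_prop}). The scope of these results is discussed in Section \ref{Sec_Disc}, and two technical lemmas are proved in the appendices.

\section{Ground states on the punctured projective space}\label{Sec_Ground}

A prime on a function denotes $\partial_x$. We set
\[
y:=\frac{r'}{r}\,,\qquad z:=\frac{F'}{F}\,,\qquad \psi:=\log\frac{r^2}{F}\,,
\]
so that $\psi'=2y-z$. The Einstein tensor of (\ref{metric}) is diagonal, with
\begin{equation}\label{Einstein}
r^2G^t{}_t=2y'+y^2-1\,,\qquad r^2G^x{}_x=2yz-y^2-1\,,\qquad r^2G^{\theta}{}_{\theta}=z'+(z-y)^2\,,
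\end{equation}
where $\theta$ is any direction along the sphere. For $\phi=F^{-1/2}v$ the Klein-Gordon equation becomes
\begin{equation}\label{defU}
(e^{2\psi}\partial_t^2-\partial_x^2-\Delta_h+U)v=0\,,\qquad U:=\frac{z'}{2}+\frac{z^2}{4}+\frac{r^2R}{6}=\frac13-\frac{\psi''}{6}-\frac{\psi'^2}{12}\,.
\end{equation}

\begin{definition}
The metric (\ref{metric}) is \emph{admissible} if $r$ and $F$ are smooth, positive and even, if $y$, $z$ and all their derivatives are bounded, and if $U\ge\frac15$.
\end{definition}

Let $g$ be admissible and let $\mathcal{H}$ be the Friedrichs extension of $e^{-2\psi}(-\partial_x^2-\Delta_h+U)$ in $L^2(e^{2\psi}\dd x\,\mathrm{dvol}_h)$. Because $\langle v,\mathcal{H}v\rangle\ge\frac15\int|v|^2\dd x\,\mathrm{dvol}_h$, all test functions lie in the domain of $\mathcal{H}^{-1/2}$. If $g$ is globally hyperbolic, then $\frac12\mathcal{H}^{-1/2}e^{-i(t-t')\sqrt{\mathcal{H}}}$ defines the two-point distribution $\tilde{\omega}_2$ of the ground state on $\tilde{M}$. Restricting $\mathcal{H}$ to $J$-invariant functions gives the ground state $\omega$ on $M$, whose two-point distribution lifts to
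\begin{equation}\label{images}
\omega_2(\,\cdot\,,\,\cdot\,)=\tilde{\omega}_2(\,\cdot\,,\,\cdot\,)+\tilde{\omega}_2(\,\cdot\,,J\,\cdot\,)\,.
\end{equation}
Both states are Hadamard \cite{SV}.

We will work in imaginary time $t_E$. The metric
\[
\bar{g}:=e^{-2\psi}\dd t_E^2+\dd x^2+h
\]
is complete. Its conformal Laplacian $\mathcal{Y}$ is unitarily equivalent to $-e^{2\psi}\partial_{t_E}^2-\partial_x^2-\Delta_h+U\ge\frac15$. We let $\bar{\mathcal{G}}$ be the kernel of $\mathcal{Y}^{-1}$. Then $\mathcal{G}:=r(x)^{-1}r(x')^{-1}\bar{\mathcal{G}}$ is the continuation of $\tilde{\omega}_2$ to imaginary time.

For $p\in\mathbb{R}$ and $\nu=n+\frac12$, $n\in\mathbb{N}_0$, we introduce the following functions of $x$:
\[
k:=pe^{\psi}\,,\qquad Q:=\sqrt{k^2+\nu^2}\,,\qquad \mu:=\frac{k^2}{Q^2}\,,\qquad W:=Q^2+U-\frac14\ge\frac15\,.
\]
Let $\Gamma(x)$ be the diagonal value of the Green's function of $-\partial_x^2+W$ on $\mathbb{R}$. For two points with the same value of $x$, separation of variables gives
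\begin{equation}\label{modesum}
\bar{\mathcal{G}}=\ms{\Gamma\,e^{ik\hat{t}}\,C_n^{(1/2)}(\Omega\cdot\Omega')}\,,\qquad \ms{v}:=\frac{e^{\psi(x)}}{4\pi^2}\sum_{\nu}\nu\int_{\mathbb{R}}v\,\dd p=\frac{1}{4\pi^2}\sum_{\nu}\nu\int_{\mathbb{R}}v\,\dd k\,.
\end{equation}
Here $\hat{t}:=e^{-\psi(x)}(t_E-t_E')$, the $C_n^{(1/2)}$ are the Legendre polynomials, and the sum converges as a distribution in $(\hat{t},\Omega)$.

Our estimates will be local and uniform, and we use the following conventions throughout. We write $\|\cdot\|_m$ for the H\"older norm of $C^m(\mathbb{R})$ and set
\[
\delta:=\tfrac14\,,\qquad s\in\{s_j:=\tfrac18+\tfrac{j}{2}\mid j\in\mathbb{N}_0\}\,,\qquad |g|_s:=\|y\|_{s+2+\delta}+\|z\|_{s+2+\delta}\,.
\]
Given $x_0\in\mathbb{R}$, the symbol $O_m(b)$ denotes a function whose norm in $C^m([x_0-1,x_0+1])$ is at most $Cb$. The constant may depend on $s$, on an upper bound for $|g|_s$ and on the constants of the theory, but on nothing else. We let $\chi$ be the translate of a fixed cut-off function, with $\chi=1$ for $|x-x_0|\le3$ and $\chi=0$ for $|x-x_0|\ge4$. In local estimates we rescale $t$ to achieve $\psi(x_0)=0$, which does not affect $y$ and $z$. Then $\psi_{\chi}:=\chi\psi$ is bounded in $C^{s+3+\delta}$. Finally, we assign the \emph{weight} $j+1$ to $y^{(j)}$ and $z^{(j)}$, and we define
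\[
\mathcal{M}v(x):=\int_{\mathbb{R}}e^{-2|\xi|}\left(v\left(x+\frac{\xi}{Q(x)}\right)-v(x)\right)\dd\xi\,.
\]

\begin{lemma}\label{Lem_modes}
There are universal polynomials $P_2$ and $P_4$ in $\mu$ and the derivatives of $\psi$, of weights at most $2$ and $4$, such that for all admissible metrics and all $p,\nu$, with $\lambda:=Q(x_0)$,
\begin{align}
\Gamma_2:=\Gamma-\frac{1}{2Q}-\frac{P_2}{Q^3}&=-\frac{\mu-\frac13}{8Q^3}\,\mathcal{M}\psi_{\chi}''+O_{s+2}(\lambda^{-3-\delta})\,,\label{exp2}\\
\Gamma_4:=\Gamma-\frac{1}{2Q}-\frac{P_2}{Q^3}-\frac{P_4}{Q^5}&=-\frac{\mu-\frac13}{32Q^5}\,\mathcal{M}\psi_{\chi}''''+O_s(\lambda^{-5-\delta})\,.\label{exp4}
\end{align}
\end{lemma}
The proof is given in Appendix \ref{App_modes}. The subtractions are of the WKB type used in \cite{AHS}. What matters for us is that the errors are controlled by $|g|_s$, although $|g|_s$ does not control $\psi''''$ in $C^s$.

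To sum the right-hand sides we use the operator $\log(-\partial_x^2)$. With Euler's constant $\gamma$ it is given by
\begin{equation}\label{deflog}
\log(-\partial_x^2)v(x)=\lim_{\epsilon\to0^+}\left(2\log\left(\frac{e^{-\gamma}}{\epsilon}\right)v(x)-\int_{|\xi|>\epsilon}\frac{v(x+\xi)}{|\xi|}\dd\xi\right)\,.
\end{equation}
This formula shows that $\log(-\partial_x^2)v=O_s(\|v\|_{s+\delta})$ when $v$ is supported in $[x_0-4,x_0+4]$.

\begin{lemma}\label{Lem_sum}
Let $\eta$ be a polynomial and $\bar{\eta}:=\int_0^1\eta(\xi^2)\dd\xi$. There is a number $c_{\eta}$ such that for all $m\ge0$ and all smooth $w$ supported in $[x_0-4,x_0+4]$
\[
\ms{Q^{-3}\eta(\mu)\mathcal{M}w'}=-\frac{\bar{\eta}}{4\pi^2}\log(-\partial_x^2)w'+c_{\eta}w'+O_m(\|w\|_m)\,.
\]
\end{lemma}
\begin{proof*}
The left-hand side equals $\int K(\xi)(w'(x+\xi)-w'(x))\dd\xi$, where $K(\xi)=\ms{Q^{-2}\eta(\mu)e^{-2Q|\xi|}}$. Substituting $k=\nu\tan\theta$ and summing a geometric series we find
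\[
K(\xi)=\frac{1}{4\pi^2}\int_0^{\pi/2}\frac{\eta(\sin^2\theta)}{\sinh(|\xi|/\cos\theta)}\dd\theta=\frac{\bar{\eta}}{4\pi^2|\xi|}+K_0(\xi)\,.
\]
The function $K$ is independent of $x$ and decays exponentially. The remainder $K_0$ has bounded variation on $\mathbb{R}$, because $1/\sinh T-1/T$ has bounded variation on $(0,\infty)$ and the total variation is invariant under rescaling. By (\ref{deflog}) the claim holds with the error $\int K_0(\xi)w'(x+\xi)\dd\xi=-\int w(x+\xi)\dd K_0(\xi)$.
\end{proof*}

\section{The stress-energy-momentum tensor}\label{Sec_Stress}

We define $T^{\mathrm{ren}}_{ab}$ by the usual Hadamard prescription \cite{Moretti,HW}. One subtracts from $\omega_2$ the Hadamard parametrix $H$, whose logarithm contains a length $\ell$, and applies the point-split form of
\begin{equation}\label{Tclass}
T_{ab}=\nabla_a\phi\nabla_b\phi-\frac12g_{ab}|\nabla\phi|^2+\frac16(G_{ab}-\nabla_a\nabla_b+g_{ab}\Box)\phi^2\,.
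\end{equation}
One then adds the local multiple of $g_{ab}$ which makes the result conserved, and an arbitrary multiple of the variational derivative of $\int R^2$. We need two standard facts about this field \cite{Wald78,BD}. The first is the trace anomaly,
\begin{equation}\label{trace}
g^{ab}\langle T^{\mathrm{ren}}_{ab}\rangle_{\omega}=\frac{1}{2880\pi^2}(R_{abcd}R^{abcd}-R_{ab}R^{ab})-\alpha\,\Box R\,,
\end{equation}
where $\alpha\in\mathbb{R}$ parametrises the arbitrary multiple. The second is that $T^{\mathrm{ren}}_{ab}$ depends on $\ell$ only through the term $-\log(\ell)\mathcal{B}_{ab}$, where
\begin{equation}\label{Bach}
\mathcal{B}^{ab}:=\frac{1}{1920\pi^2}\frac{2}{\sqrt{|\det g|}}\frac{\delta}{\delta g_{ab}}\int C_{cdef}C^{cdef}\,\mathrm{dvol}_g
\end{equation}
is a multiple of the Bach tensor. It is conserved, trace-free and conformally covariant, and it vanishes for conformally flat metrics. The constants $\alpha$ and $\ell$ exhaust the renormalisation freedom.

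By symmetry the stress tensor of the ground state is diagonal. We describe it by the even functions
\[
\tau_i:=r^4\langle (T^{\mathrm{ren}})^i{}_i\rangle_{\omega}\,,\qquad i\in\{t,x,\theta\}\quad\text{(no summation)}\,.
\]
They can be computed in imaginary time \cite{Wald79,Sanders15}. Indeed, they only involve the values and second time derivatives of $\omega_2-H$ at equal times. For distinct spatial points, passing to imaginary time preserves the former and reverses the sign of the latter, for both $\omega_2$ and $H$. The imaginary time expression makes sense for every admissible metric, and we use it to define $\tau_i$ even when $g$ is not globally hyperbolic. We set
\[
S[g]:=\tau_t-2\tau_x-\tau_{\theta}\,,\qquad Z[g]:=\tau_t+\tau_x+2\tau_{\theta}\,,\qquad \sigma:=\log\frac{r}{\ell}\,,\qquad\beta:=\frac{1}{960\pi^2}\,.
\]

\begin{proposition}\label{Prop_T}
There are a universal number $C_*>0$ and a constant $d$, depending only on $\alpha$, such that the following hold for admissible metrics, with $\ell_*:=C_*\ell$.
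\begin{enumerate}
\item Near any $x_0$ we have
\begin{align}
S[g]&=\beta\left(\log(-\partial_x^2)+\log\frac{\ell_*^2}{r^2}\right)\psi_{\chi}''''+d\,(r^2R)''+O_s(1+|\sigma(x_0)|)\,,\label{Sexp}\\
Z[g]&=-\alpha(r^2R)''+O_s(1)\,.\label{Zexp}
\end{align}
\item The functions $\tau_i^0:=\tau_i-\sigma r^4\mathcal{B}^i{}_i$ depend on the metric only through $(y,z)$, and $\|\tau^0_i\|_s$ is bounded in terms of $|g|_{s+1}$.
\item If $\sup_j|g_j|_s<\infty$ for all $s$ and $(y_j,z_j)\to(y,z)$ locally uniformly, then $\tau_i^0[g_j]\to\tau_i^0[g]$ locally uniformly, together with all derivatives.
\end{enumerate}
\end{proposition}
\begin{proof*}
By a \emph{local term} of weight $j$ we mean an expression $f+\sigma\tilde{f}$, where $f$ and $\tilde{f}$ are fixed polynomials of weight at most $j$ in $y$, $z$ and their derivatives.

\emph{Step 1: the image term.} Let $\tau_i^J$ be the contribution of the second term in (\ref{images}). Near the diagonal this term is a smooth bisolution. By conformal covariance, $\tau_i^J$ is obtained by applying (\ref{Tclass}) for $\bar{g}$ to $\bar{\mathcal{G}}(\,\cdot\,,J\,\cdot\,)$. A point and its image have $\bar{g}$-distance at least $\pi$. Near both points $\mathcal{Y}$ is uniformly elliptic, with coefficients bounded in $C^{s+1+\delta}$. Off the diagonal $\bar{\mathcal{G}}$ solves the homogeneous equation in each variable. The bound $\|\mathcal{Y}^{-1}\|\le5$ and interior estimates in one variable after the other therefore bound $\bar{\mathcal{G}}$ pointwise near such pairs. Schauder estimates for $\mathcal{Y}\otimes1+1\otimes\mathcal{Y}$ then bound it in $C^{s+3}$. Hence $\tau_i^J=O_s(1)$.

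\emph{Step 2: reduction to mode sums.} Fix $x$ and restrict $r^2(\mathcal{G}-H)$ to pairs of points with this value of $x$. This gives a $C^2$ function of $(\hat{t},\Omega)$ near $(0,\Omega')$. Apply to it the operators $1$, $-\partial_{\hat{t}}^2$ and $\frac14-\Delta_h$, and call the values at $(0,\Omega')$ respectively $\Phi$, $\Theta_1$ and $\Theta_2$. We claim that
\begin{equation}\label{moments}
\Phi-\ms{\Gamma_2}\,,\qquad \Theta_1-\ms{k^2\Gamma_4}\,,\qquad\Theta_2-\ms{\nu^2\Gamma_4}
\end{equation}
are local terms of weights $2$, $4$ and $4$.

Since $\psi$ is smooth, (\ref{exp4}) gives $\Gamma_4=O(Q^{-5-\delta})$. The contribution of $\Gamma_4$ to (\ref{modesum}) is therefore $C^2$ and can be differentiated term by term. The contribution of $\Gamma-\Gamma_4$ is a finite linear combination of fixed distributions in $(\hat{t},\Omega)$, whose coefficients are local terms of weight $4$. The same is true of $r^2H$, up to a $C^2$ function with vanishing two-jet. To see this one expands the world function and the Hadamard coefficients of the metric $r(x)^{-2}r^2\bar{g}$ in Taylor series, in $\hat{t}$ and normal coordinates on the sphere. The derivatives of this metric at $x$ are polynomials in $y$, $z$ and their derivatives, and the constant $r(x)$ enters only through $\sigma$, in the logarithm.

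Consider the finite-dimensional space spanned by the germs of all these fixed distributions. Taking the two-jet at $(0,\Omega')$ is a linear map on its subspace of $C^2$ germs, and we fix a linear extension to the whole space. Applying this extension proves the claim for $\Theta_1$ and $\Theta_2$. For $\Phi$ we argue in the same way with $\Gamma_2$ and continuous germs.

Now $r^2\langle\phi^2\rangle=\Phi$, and the point-split squares of the derivatives of $\phi$ along $t_E$ and along the sphere are $r^{-4}\Theta_1$ and $r^{-4}(\Theta_2-\frac14\Phi)$. The square of the radial derivative follows from the identity $|\nabla\phi|^2=(\frac12\Box-\frac16R)\phi^2$. After point-splitting this holds up to a curvature polynomial of weight $4$, because $H$ is not an exact bisolution. Hence (\ref{Tclass}) gives
\begin{equation}\label{taui}
\tau_i=c_1\Theta_1+c_2\Theta_2+c_3\Phi''+f_1\Phi'+f_2\Phi+(\text{local term of weight }4)+\tau_i^J\,,
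\end{equation}
with constants $c_j$ and polynomials $f_j$ of weight at most $j$, all depending on $i$. For $\tau_x-\tau_t$ the first three terms are $-2\Theta_1-\Theta_2+\frac13\Phi''$.

\emph{Step 3: the top order part.} We insert Lemma \ref{Lem_modes} in (\ref{moments}) and use Lemma \ref{Lem_sum}. The errors are summable, because $\sum_{\nu}\nu\int\lambda^{-3-\delta}\dd p<\infty$. For $\eta=\mu-\frac13$ we have $\bar{\eta}=0$, so $\Phi$ is a local term of weight $2$ plus $O_{s+2}(1)$. Next, $2k^2+\nu^2=(1+\mu)Q^2$, and $\eta=(1+\mu)(\mu-\frac13)$ has $\bar{\eta}=\frac{4}{45}$. Therefore
\[
2\Theta_1+\Theta_2=\frac{1}{1440\pi^2}\log(-\partial_x^2)\psi_{\chi}''''+(\text{local term of weight }4)+O_s(1)\,.
\]
Equation (\ref{trace}) shows that $Z[g]$ is local and satisfies (\ref{Zexp}). From $S[g]=\frac32(\tau_t-\tau_x)-\frac12Z[g]$ we obtain
\[
S[g]=\beta\log(-\partial_x^2)\psi_{\chi}''''+f+\sigma\tilde{f}+O_s(1)\,,
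\]
where $f+\sigma\tilde{f}$ is a local term of weight $4$.

Neither the mode sums nor $\tau_i^J$ depend on $\ell$, so the coefficient of $\sigma$ in $\tau_i$ is $r^4\mathcal{B}^i{}_i$. For $\bar{g}$ we have $C_{abcd}C^{abcd}=\frac43(1+\psi''-\psi'^2)^2$. Varying $\psi$ in (\ref{Bach}) shows that the term of $r^4\mathcal{B}^t{}_t$ with a fourth derivative is $-\psi''''/(720\pi^2)$. By conservation $\mathcal{B}^x{}_x$ has no such term. Since $\mathcal{B}$ is trace-free, $\tilde{f}=-2\beta\psi''''+O_s(1)$.

All monomials of weight at most $4$ are $O_s(1)$, except for $y'''$ and $z'''$. Because $\psi''''=2y'''-z'''$ and $(r^2R)''=-2y'''-2z'''+O_s(1)$, we can write
\[
f=\beta\log(C_*^2)\,\psi''''+d\,(r^2R)''+O_s(1)\,,
\]
which defines $C_*$ and $d$. A change of $\alpha$ only affects $d$. This proves (\ref{Sexp}).

\emph{Step 4.} The second statement follows in the same way from (\ref{taui}), because $|g|_{s+1}$ controls $y'''$ and $z'''$ in $C^{s+\delta}$. For the third it then suffices to prove pointwise convergence. The potentials $W_j\ge\frac15$ converge locally with all derivatives. Their Green's functions are bounded by $\frac{\sqrt5}{2}e^{-|x-x'|/\sqrt5}$, so these converge too. Lemma \ref{Lem_modes} provides summable majorants for the mode sums in (\ref{moments}), including two derivatives of the first one. Furthermore, $\bar{\mathcal{G}}_j\to\bar{\mathcal{G}}$ as distributions, because their Fourier modes converge boundedly. The uniform bounds of Step 1 then give the convergence of $\tau_i^J$.
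\end{proof*}

\begin{remark}
The coefficients of $\log(-\partial_x^2)$ and $\log r$ in (\ref{Sexp}) were found independently, from the mode sum and from (\ref{Bach}). They combine into the logarithm of the physical wave number, as they should.
\end{remark}

\section{The throat and Einstein's static universe}\label{Sec_Throat}

The metric with $r=1$ and $F=\cosh x$ is $AdS_2\times\mathbb{S}^2$. It has $y=0$, $z=\tanh x$ and $U=\frac14+\frac14\sech^2x$, so it is admissible. The map $(x,\Omega)\mapsto(\tanh x,\Omega\sech x)\in\mathbb{S}^3$ identifies it with
\[
\cosh^2(x)\,(-\dd t^2+h_{\mathbb{S}^3})
\]
away from two poles, and it turns $J$ into the antipodal map. In particular $\mathcal{B}_{ab}=0$.

We recall two results of \cite{Sanders} for the unit Einstein static universe. First, let $w_2$ be a smooth bisolution near the diagonal, invariant under time translations, rotations and exchange of its arguments. Then its stress tensor is a perfect fluid with the constant energy density $\partial_t\partial_{t'}w_2|_{\mathrm{diagonal}}$, and for a massless field it is trace-free. Second, for a symmetric \emph{state} on $\mathbb{R}\times\mathbb{S}^3$ the difference $w_2$ from the ground state is a sum of modes with non-negative coefficients, so its energy density is non-negative. The image term in (\ref{images}) has all the symmetries required for the first result. The second does not apply, because the image term removes the odd modes altogether.

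\begin{proposition}\label{Prop_throat}
For $y=0$ and $z=\tanh x$ the function $A_0:=\frac12(\tau_t-\tau_x)$ satisfies
\[
A_0(x)=\frac{\sech^4x}{48\pi^2}\,,\qquad \mathcal{E}_0:=\int_0^{\infty}A_0(x)\sech x\,\dd x=\frac{1}{256\pi}\,.
\]
\end{proposition}
\begin{proof*}
Here $\bar{g}$ is the metric of $\mathbb{H}^2\times\mathbb{S}^2$. Let $\vartheta$ be the distance on $\mathbb{S}^3$ and $d_H$ the distance on $\mathbb{H}^2$. The ground state of Einstein's static universe has the two-point function $(8\pi^2)^{-1}(\cos(t-t')-\cos\vartheta)^{-1}$. By conformal covariance
\[
\frac{\sech x\sech x'}{8\pi^2(\cosh(t_E-t_E')-\cos\vartheta)}=\frac{1}{8\pi^2(\cosh d_H-\Omega\cdot\Omega')}
\]
is a fundamental solution of $\mathcal{Y}$. It is square integrable away from its singularity, so it equals $\bar{\mathcal{G}}$. It is also invariant under the isometries of $\mathbb{H}^2$, so the first term of (\ref{images}) contributes equally to $\tau_t$ and $\tau_x$.

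The second term is the conformal transform of $w_2=(8\pi^2)^{-1}(\cos(t-t')+\cos\vartheta)^{-1}$. This bisolution has energy density $-1/(32\pi^2)$ and hence pressure $-1/(96\pi^2)$. It follows that $\tau^J_t=\sech^4x/(32\pi^2)$ and $\tau^J_x=-\sech^4x/(96\pi^2)$. Finally, $\int_0^{\infty}\sech^5x\,\dd x=\frac{3\pi}{16}$.
\end{proof*}
The negative Casimir energy of $\mathbb{R}\times\mathbb{RP}^3$ which appears here is well known, cf.~\cite{DB}.

\section{The semi-classical Einstein equation}\label{Sec_SCE}

The stress tensor of the Maxwell field has the mixed components $\frac{q^2}{2r^4}\mathrm{diag}(-1,-1,1,1)$. It drops out of the equations for $G^x{}_x+G^{\theta}{}_{\theta}$ and $G^t{}_t-G^x{}_x$. By (\ref{Einstein}) these two equations are
\begin{equation}\label{ODE}
F''=\left(1+\frac{\kappa B}{r^2}\right)F\,,\qquad \left(\frac{r'}{F}\right)'=\frac{\kappa A}{rF}\,,
\end{equation}
where $A=\frac12(\tau_t-\tau_x)$ and $B=\tau_x+\tau_{\theta}$. Equivalently,
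\begin{equation}\label{AB}
A=\frac{S}{3}+\frac{Z}{6}\,,\qquad B=\frac{Z-S}{3}
\end{equation}
with $(S,Z)=(S[g],Z[g])$. Conversely, suppose that these equations hold. The conserved tensor $E_{ab}:=G_{ab}-\kappa\langle T^{\mathrm{ren}}_{ab}\rangle_{\omega}$ then has $E^t{}_t=E^x{}_x=-E^{\theta}{}_{\theta}$, and its conservation law says that $r^4E^x{}_x$ is constant. Evaluating at $x=0$ we see that (\ref{SCE}) holds with
\begin{equation}\label{charge}
\tfrac12\kappa q^2=r(0)^2+\kappa\tau_x(0)\,,
\end{equation}
provided that the right-hand side is positive.

\begin{theorem}\label{Thm_main}
Fix $\kappa>0$ and renormalisation constants with
\begin{equation}\label{range}
\alpha>0\,,\qquad \ell^2>\frac{\kappa}{960\pi^2e\,C_*^2}\,,
\end{equation}
where $C_*$ is the universal number of Proposition \ref{Prop_T}. For every sufficiently large $r_0$ there are a charge $q>0$ and a globally hyperbolic, admissible metric (\ref{metric}) on $M$ with $r(0)=r_0$, such that the ground state $\omega$ solves the semi-classical Einstein equation (\ref{SCE}).
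\end{theorem}

The proof occupies the rest of this section. We treat $u=(S,Z)$ as the unknown, solve (\ref{ODE}) for the metric, and look for a fixed point. From now on all constants are independent of $r_0$. We introduce the comparison function
\[
\rho(x):=r_0+\frac{\kappa\mathcal{E}_0}{r_0}\cosh x\,.
\]
It satisfies $|\rho^{(j)}|\le\rho$, $|x|\le C\log\rho$ and $\int\rho^{-c}\dd x\le C_cr_0^{-c}\log r_0$ for $c>0$.

\begin{definition}
A \emph{source} is a pair $u=(S,Z)$ of smooth even functions such that all derivatives of $\rho^{-2}u$ are bounded and
\begin{equation}\label{source}
|S|,|Z|\le\rho^{1/4}\,,\qquad |\mathcal{E}(u)-\mathcal{E}_0|\le\tfrac12\mathcal{E}_0\,,\qquad\text{where}\quad \mathcal{E}(u):=\int_0^{\infty}A\sech x\,\dd x
\end{equation}
and $A$, $B$ are given by (\ref{AB}).
\end{definition}

\begin{lemma}\label{Lem_ODE}
For all sufficiently large $r_0$ and every source $u$, the solution of (\ref{ODE}) with $F(0)=1$, $r(0)=r_0$ and $F'(0)=r'(0)=0$ is global and defines an admissible metric $g_u$. Uniformly in $u$ and $x\ge0$,
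\begin{align}
F&=(1+O(r_0^{-1}))\cosh x\,,\qquad z=\tanh x+O(r_0^{-1})\,,\label{estF}\\
\frac{r'}{F}&=\frac{\kappa}{r_0}\left(\int_0^xA(\xi)\sech\xi\,\dd\xi+O(r_0^{-3/4})\right)\,,\label{estr'}\\
r&=r_0+\frac{\kappa\mathcal{E}(u)}{r_0}\cosh x+O(r_0^{-3/4}\rho)\,.\label{estr}
\end{align}
In particular $\frac13\rho\le r\le2\rho$. Moreover, $y=O(1)$ everywhere and $y=O(r_0^{-1})$ for $|x|\le\log r_0$. Finally, $|g_u|_s$ and $\|\log(r/\rho)\|_{s+3+\delta}$ are bounded in terms of $\|\rho^{-2}u\|_{s+1+\delta}$.
\end{lemma}
\begin{proof*}
The solution is even, and $|A|,|B|\le\rho^{1/4}$. Consider the maximal interval $[0,x_1)$ on which it exists with $F>0$ and $r>\frac14\rho$. There $\int\kappa r^{-2}|B|\dd x\le r_0^{-1}$. The Volterra equation
\[
F(x)=\cosh x+\int_0^x\sinh(x-\xi)\,(\kappa r^{-2}BF)(\xi)\,\dd\xi\,,
\]
its derivative, and the inequality $\cosh(x-\xi)\cosh\xi\le\cosh x$ give (\ref{estF}).

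Next, $r'/F=\kappa\int_0^xA/(rF)=O(r_0^{-3/4})$, so $|r-r_0|\le Cr_0^{-3/4}\cosh x$. Consequently
\[
\left|\frac{1}{rF}-\frac{\sech x}{r_0}\right|\le C\left(r_0^{-7/4}\rho^{-1}+r_0^{-2}\sech x\right)\,.
\]
Multiplying by $\rho^{1/4}$ and integrating gives (\ref{estr'}). Since $\rho(\xi)\le\rho(x)e^{\xi-x}$ for $\xi\ge x$, we have $\int_x^{\infty}|A|\sech\xi\,\dd\xi\le C\rho^{1/4}\sech x$. Hence
\[
r'=\frac{\kappa}{r_0}\left(\mathcal{E}(u)+O(r_0^{-3/4})\right)\cosh x+O(r_0^{-1}\rho^{1/4})\,.
\]
This implies (\ref{estr}) and the bounds on $y$. By (\ref{source}) we then have $\frac13\rho\le r\le2\rho$, so $x_1=\infty$.

Equations (\ref{ODE}) are equivalent to
\begin{equation}\label{Riccati}
z'=1-z^2+\kappa r^{-2}B\,,\qquad y'=yz-y^2+\kappa r^{-2}A\,.
\end{equation}
Together with $(\log(r/\rho))'=y-\rho'/\rho$ they give the bounds on higher derivatives by induction. They also give
\begin{equation}\label{top}
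\psi''=\kappa r^{-2}S+2yz-2y^2+z^2-1\,,\qquad r^2R=-\kappa r^{-2}Z\,.
\end{equation}
Finally, (\ref{defU}) yields $U=\frac12-\frac14z^2+O(r_0^{-7/4})\ge\frac15$.
\end{proof*}

We need to solve $u=\mathcal{T}(u):=(S[g_u],Z[g_u])$. By (\ref{Sexp}) and (\ref{top}) the map $\mathcal{T}$ loses more than two derivatives. However, its top order part has constant coefficients in the proper distance $X:=\int_0^xr$ of $g_u$. We set
\[
\mathcal{L}:=-\partial_X^2\log(-\ell_*^2\partial_X^2)\,,\qquad \mathcal{D}(v_1,v_2):=\kappa\left(\beta\mathcal{L}v_1+d\,\partial_X^2v_2\,,\ -\alpha\,\partial_X^2v_2\right)\,.
\]
Away from the origin the convolution kernel of $\mathcal{L}$ is a multiple of $|X|^{-3}$. Since $\partial_Xr=y$ is bounded, $\rho$ grows at most linearly in $X$, so $\mathcal{L}$ acts on smooth functions which are $O(\rho^{1/4})$. The operator $1+\mathcal{D}$ is triangular, with the diagonal symbols
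\begin{equation}\label{symbols}
L_1(k)=1+\beta\kappa k^2\log(\ell_*^2k^2)\,,\qquad L_2(k)=1+\alpha\kappa k^2\,.
\end{equation}
Under (\ref{range}) both are strictly positive and grow at least quadratically.

\begin{lemma}\label{Lem_lin}
Let $u$ be a source, let $g=g_u$, and write $\rho_0:=\rho(x_0)$.
\begin{enumerate}
\item If $v$ is smooth with $|v|\le\rho^{1/4}$ and $w:=\chi r^{-2}v$, then $\partial_X^2v=w''+O_s(\|w\|_{s+1})$ and
\[
\mathcal{L}v=-\left(\log(-\partial_x^2)+\log\frac{\ell_*^2}{r^2}\right)w''+O_s\left(\|w\|_{s+1+\delta}\log\rho_0+\rho_0^{-7/4}\right)\,.
\]
\item On smooth functions which are $O((1+|X|)^{1/4})$ the operator $1+\mathcal{D}$ has a right inverse $(1+\mathcal{D})^{-1}$, given by convolution in $X$ with a fixed even kernel. Both operators preserve convergence in $C^{\infty}(\mathbb{R})$ for sequences with a common bound of this form.
\item If $f$ is smooth with $\|f/\log\rho\|_s\le1$ and $v=(1+\mathcal{D})^{-1}f$, then $v$ and $\partial_X^2v$ are $O_s(\log\rho_0)$.
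\end{enumerate}
\end{lemma}
This is proved in Appendix \ref{App_lin}. For a source $u$ we now define
\begin{equation}\label{Psi}
\Psi(u):=(1+\mathcal{D})^{-1}\left(\mathcal{T}(u)+\mathcal{D}u\right)\,,
\end{equation}
where $\mathcal{D}$ is formed with $g_u$. Any fixed point of $\Psi$ satisfies $u=\mathcal{T}(u)$. The next lemma shows that $\Psi$ gains half a derivative.

\begin{lemma}\label{Lem_gain}
If $u$ is a source with $\|\rho^{-2}u\|_{s+5/4}\le b$, then $\Psi(u)$ is well defined, smooth and even, and
\[
\|\Psi(u)/\log\rho\|_s\le C(s,b)\,,\qquad \|\rho^{-2}\Psi(u)\|_{s+7/4}\le C(s,b)\,r_0^{-1/8}\,.
\]
\end{lemma}
\begin{proof*}
By Lemma \ref{Lem_ODE}, $|g_u|_s$ is bounded in terms of $b$. So are the $C^{s+1+\delta}$ norms of $w_S:=\chi r^{-2}S$ and $w_Z:=\chi r^{-2}Z$. Equation (\ref{top}) shows that $\psi_{\chi}''-\kappa w_S$ is bounded in $C^{s+2+\delta}$, and that $(r^2R)''=-\kappa w_Z''$ near $x_0$. We substitute this in (\ref{Sexp}, \ref{Zexp}) and compare with the first part of Lemma \ref{Lem_lin}. The top order terms cancel, leaving
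\[
\mathcal{T}(u)+\mathcal{D}u=O_s(\log\rho_0)
\]
uniformly in $x_0$. By the third part of that lemma $\Psi(u)=O_s(\log\rho_0)$ and, since $\partial_x=r\partial_X$, also $\Psi(u)=O_{s+2}(\rho_0^2\log\rho_0)$. Interpolation gives $\rho^{-2}\Psi(u)=O_{s+7/4}(\rho_0^{-1/4}\log\rho_0)$, and $\rho_0\ge r_0$.
\end{proof*}

Let $u_0:=(3A_0,0)$. We define $b_0:=1$ and choose $b_{j+1}\ge C(s_j,b_j)$ recursively, independently of $r_0$. We take these numbers large enough that $u_0$ lies in
\[
\mathcal{K}:=\left\{\text{sources }u\ \middle|\ \|\rho^{-2}u\|_{s_j+5/4}\le b_j\ \text{for all }j\in\mathbb{N}_0\right\}
\]
for all large $r_0$. The set $\mathcal{K}$ is convex, closed and bounded in $C^{\infty}(\mathbb{R},\mathbb{R}^2)$, and hence compact. Because $s_j+\frac74=s_{j+1}+\frac54$, Lemma \ref{Lem_gain} shows that $\Psi(u)$ satisfies the bounds with $j\ge1$ for all $u\in\mathcal{K}$. The case $s=s_0$ of that lemma shows that for large $r_0$ it also satisfies the bound with $j=0$ and the first condition in (\ref{source}). The remaining condition is supplied by the throat.

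\begin{lemma}\label{Lem_limit}
Let $\tilde{A}$ be the function (\ref{AB}) associated with $\Psi(u)$. As $r_0\to\infty$ we have $\tilde{A}\to A_0$, both locally uniformly and in $L^1(\sech x\,\dd x)$, uniformly for $u\in\mathcal{K}$. Moreover, $\tau_x[g_u](0)=O(1)$.
\end{lemma}
\begin{proof*}
Take any sequence $r_0\to\infty$ with corresponding $u\in\mathcal{K}$. Every $|g_u|_s$ stays bounded. By (\ref{Psi}),
\[
\Psi(u)-\mathcal{T}(u)=\mathcal{D}u-\mathcal{D}\Psi(u)\,.
\]
If $v$ is a component of $u$ or of $\Psi(u)$, then $w=\chi r^{-2}v$ is $O(\rho_0^{-7/4})$ in the supremum norm and bounded in every $C^m$. By interpolation it is $O(\rho_0^{-1})$ in every $C^m$. The first part of Lemma \ref{Lem_lin} gives $|\Psi(u)-\mathcal{T}(u)|\le C\rho^{-1}\log\rho$, which tends to zero uniformly. We may therefore replace $\tilde{A}$ by $\frac12(\tau_t-\tau_x)[g_u]$.

We write $\tau_i=\tau_i^0+\sigma r^4\mathcal{B}^i{}_i$. On $|x|\le\log r_0$ the functions $y$ and $z-\tanh x$ are $O(r_0^{-1})$, so by interpolation each of their derivatives is $O(r_0^{-1/2})$. The polynomial $r^4\mathcal{B}^i{}_i$ vanishes for the throat of Section \ref{Sec_Throat}. Hence $\sigma r^4\mathcal{B}^i{}_i=O(r_0^{-1/2}\log r_0)$ on this interval. Elsewhere it is $O(\log\rho)$, and $\int_{\log r_0}^{\infty}\log\rho\,\sech x\,\dd x\to0$. By Propositions \ref{Prop_T} and \ref{Prop_throat}, the $\tau_i^0$ are uniformly bounded and $\frac12(\tau_t^0-\tau_x^0)\to A_0$ locally uniformly. Dominated convergence completes the proof.
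\end{proof*}

\smallskip\par\noindent\emph{Proof of Theorem \ref{Thm_main}.}
By Lemma \ref{Lem_limit}, $\mathcal{E}(\Psi(u))\to\mathcal{E}_0$ uniformly on $\mathcal{K}$. Thus $\Psi(\mathcal{K})\subset\mathcal{K}$ for all sufficiently large $r_0$.

Fix such an $r_0$ and let $u_j\to u$ in $\mathcal{K}$. The solutions of (\ref{ODE}) converge in $C^{\infty}(\mathbb{R})$, and so do the coordinates $X$ and their inverses. Proposition \ref{Prop_T} gives $\mathcal{T}(u_j)\to\mathcal{T}(u)$. As functions of their respective coordinates $X$, both $u_j$ and $\mathcal{T}(u_j)+\mathcal{D}u_j$ have a common bound $C(r_0+|X|)^{1/4}$. The second part of Lemma \ref{Lem_lin} then gives $\Psi(u_j)\to\Psi(u)$.

By the Schauder-Tychonoff theorem $\Psi$ has a fixed point $u\in\mathcal{K}$. The metric $g_u$ satisfies (\ref{ODE}, \ref{AB}) with $(S,Z)=(S[g_u],Z[g_u])$. By Lemma \ref{Lem_limit} the right-hand side of (\ref{charge}) is $r_0^2+O(1)>0$, which determines $q$. By Lemma \ref{Lem_ODE} the spatial metric is complete and the lapse $N:=F/r$ lies between two positive constants. Hence $g_u$ is globally hyperbolic, the $\tau_i$ are those of its ground state, and (\ref{SCE}) holds.\hfill$\Box$

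\section{Properties of solutions}\label{Sec_Prop}

\begin{theorem}\label{Thm_prop}
For sufficiently large $r_0$ the solutions constructed in Theorem \ref{Thm_main} have the following properties, where $o(1)$ refers to $r_0\to\infty$.
\begin{enumerate}
\item $(M,g)$ is geodesically complete, and $r$ increases strictly from $r_0$ to $\infty$ on $x\ge0$.
\item In the static orthonormal frame $|\nabla^j\mathrm{Riem}|\le C_jr^{-2-j}$ for all $j\in\mathbb{N}_0$, with $C_j$ independent of $r_0$.
\item $(M,g)$ is asymptotically flat. After a rescaling of $t$, the metric differs near infinity from a Schwarzschild metric of mass $(r_0+o(1))/G_N$ by terms whose $j$-th derivatives are $O(r^{-3/2-j})$.
\item A radial light ray sent in from infinity at any time returns to infinity, along a curve which cannot be deformed into the asymptotic region. Measured by clocks at infinity, it spends the time
\[
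(1+o(1))\frac{32\pi r_0^3}{G_N}
\]
in the region $r\le2r_0$.
\end{enumerate}
\end{theorem}
\begin{proof*}
Along any geodesic $N^2\dot{t}$ is conserved. Since $N$ is bounded below, $\dot{t}$ and the spatial speed are bounded. The spatial metric is complete, so the geodesic is complete. By Lemma \ref{Lem_limit}, $A>0$ on $[0,1]$, so (\ref{ODE}) gives $r'>0$ on $(0,1]$. For $x\ge1$ the integral in (\ref{estr'}) converges uniformly to $\int_0^xA_0\sech\xi\,\dd\xi$, which has a positive lower bound. This proves the first statement.

The frame components of $r^{2+j}\nabla^j\mathrm{Riem}$ are polynomials in $y$, $z$ and their derivatives. These are bounded on $\mathcal{K}$ independently of $r_0$, which proves the second statement.

For the third we use the mass function $\mathfrak{m}:=\frac{r}{2}(1-y^2)$. On $x>0$ the spatial metric is $(1-2\mathfrak{m}/r)^{-1}\dd r^2+r^2h$. Equations (\ref{Einstein}) and (\ref{SCE}) give
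\[
\mathfrak{m}'=\frac{\kappa r'}{2r^2}\left(\frac{q^2}{2}-\tau_t\right)\,.
\]
By Proposition \ref{Prop_T}, the $\tau_i$ and all their $x$-derivatives are $O(\log r)$. Since $\mathfrak{m}(0)=\frac12r_0$ and $\frac12\kappa q^2=r_0^2+O(1)$, the limit $\mathfrak{m}_{\infty}$ exists and equals $r_0+o(1)$.

Now fix $r_0$ and let $x\to\infty$, so that $r$ is comparable to $e^x$. Then $\mathfrak{m}=\mathfrak{m}_{\infty}+O(r^{-1}\log r)$ and $y=1-\mathfrak{m}_{\infty}/r+O(r^{-3/2})$. From (\ref{Riccati}) we have $(z-1)'=-(1+z)(z-1)+O(r^{-2}\log r)$, which with (\ref{estF}) gives $z=1+O(r^{-3/2})$. Integrating $(\log N)'=z-y$ we find
\[
N=N_{\infty}\left(1-\frac{\mathfrak{m}_{\infty}}{r}+O(r^{-3/2})\right)\,.
\]
Differentiating the equations for $\mathfrak{m}$, $z$ and $N$ shows that the error bounds persist under repeated application of $r\partial_r=y^{-1}\partial_x$.

A radial light ray lifts to a curve in $\tilde{M}$ with fixed $\Omega$ and $\dd t=r^2F^{-1}|\dd x|$, running from $x=+\infty$ to $x=-\infty$. A curve in the asymptotic region of $M$ lifts to a curve in a single end of $\tilde{M}$, so the ray cannot be deformed into that region. By (\ref{estF}, \ref{estr}) and dominated convergence,
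\[
\int_{r\le2r_0}\frac{r^2}{F}\dd x=(1+o(1))\,r_0^2\int_{\mathbb{R}}\sech x\,\dd x=(\pi+o(1))r_0^2\,,\qquad N_{\infty}=(1+o(1))\frac{r_0}{\kappa\mathcal{E}_0}\,,
\]
where we used $\mathcal{E}(u)\to\mathcal{E}_0$. The transit time is the product of these two numbers, and $\kappa\mathcal{E}_0=G_N/32$.
\end{proof*}

\section{Discussion}\label{Sec_Disc}

We have shown that the vacuum energy of one free field can hold open a static wormhole of arbitrarily large size, with Newton's constant and the renormalisation constants kept fixed. Within semi-classical gravity this gives an affirmative answer to the question whether quantum fields can support a traversable wormhole. It also realises, in an asymptotically flat four-dimensional setting, the eternal quotient wormholes anticipated in \cite{FGM}. The leading term of the transit time does not depend on the renormalisation constants, and it scales with the radius as in \cite{MMP}. It is much longer than the time $O(r_0)$ needed to travel around the mouth. The light rays through the throat are therefore not achronal, so they do not conflict with the achronal averaged null energy condition \cite{GO}.

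Our result has several restrictions. The wormhole has a single mouth, and its magnetic field is twisted. The twist can be absorbed in an ordinary non-abelian gauge group: $\mathcal{F}$ is proportional to the curvature of the Levi-Civita connection of $\mathbb{RP}^2$, pulled back to $M$. Through $O(2)\subset SO(3)$ this is a Yang-Mills field, which has the same stress tensor for a suitable coupling constant. The condition (\ref{range}) ensures that the symbols (\ref{symbols}) have no real zeros. Such zeros correspond to the tachyonic modes known from perturbations of flat space \cite{Horowitz}, and we make no claim when they are present. Conformal coupling was used to remove the logarithm from the trace equation. We have not proved uniqueness or dynamical stability of the solutions.

Finally, (\ref{SCE}) neglects the fluctuations of the metric and of the Maxwell field. This is usually justified by taking a large number $n_f$ of matter fields. Our theorems cover that case, because $n_f$ copies of the scalar field simply replace $\kappa$ by $n_f\kappa$ and $q^2$ by $q^2/n_f$ in (\ref{SCE}).

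\appendix

\section{Derivation of Equations (\ref{exp2}) and (\ref{exp4})}\label{App_modes}

By the maximum principle, the Green's function of $-\partial_x^2+W$ lies between $0$ and $\frac{\sqrt5}{2}e^{-|x-x'|/\sqrt5}$. Its diagonal $\Gamma$ is a product of two homogeneous solutions, so it solves
\begin{equation}\label{third}
v'''=4Wv'+2W'v\,.
\end{equation}
Near $x_0$ the function $\lambda^{-2}W$ is bounded in $C^{s+1+\delta}$. Rescaling intervals of length comparable to $\lambda^{-1}$ shows that every solution of (\ref{third}) satisfies
\begin{equation}\label{interior}
v=O_{s+2}\Big(\lambda^{s+2}\sup_{|x-x_0|\le2}|v|\Big)\,.
\end{equation}
We first assume that $\lambda$ exceeds a large constant, depending on $s$ and on the bound for $|g|_s$.

\emph{Localisation.} Replace $\psi$ by $\psi_{\chi}$ in the definition of $W$. The new potential is at least $c\lambda^2$ everywhere, and it agrees with the old one for $|x-x_0|\le3$. For $|x'-x_0|\le2$, the difference of the two Green's functions is a bounded homogeneous solution on $|x-x_0|\le3$. By the maximum principle it is $O(e^{-c'\lambda})$ for $|x-x_0|\le2$. The difference of the diagonals solves (\ref{third}), so by (\ref{interior}) it is negligible in (\ref{exp2}, \ref{exp4}). We may thus assume that $\psi=\psi_{\chi}$. Then $a:=Q/\lambda$, $a^{-1}$ and $\mu$ are bounded in $C^{s+3+\delta}(\mathbb{R})$.

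\emph{The Born series.} We introduce the Liouville coordinate $\zeta:=\int_{x_0}^xa$. The H\"older norms that we use are uniformly equivalent in $x$ and in $\zeta$. We have
\[
-\partial_x^2+W=a^{3/2}(-\partial_{\zeta}^2+\lambda^2+V)a^{1/2}\,,\qquad a^2V=U-\frac14+\frac12(\log a)''-\frac14(\log a)'^2\,.
\]
Because $(\log a)'=\mu\psi'$ and $\mu'=2\mu(1-\mu)\psi'$, the expressions
\[
P_2:=-\frac14a^2V\,,\qquad P_4:=\frac{1}{16}a^4(3V^2-V_{\zeta\zeta})
\]
are polynomials of the required form. Furthermore,
\begin{equation}\label{Vtop}
V=\frac{\mu-\frac13}{2a^2}\psi''+V_1\,,\qquad V_{\zeta\zeta}=\frac{\mu-\frac13}{2a^4}\psi''''+V_3\,,
\end{equation}
where $V_j$ involves at most $j$ derivatives of $\psi$. Thus $V$, $V_1$ and $V_3$ are bounded in $C^{s+1+\delta}$, $C^{s+2+\delta}$ and $C^{s+\delta}$, respectively. Expanding the resolvent in $V$ gives
\begin{equation}\label{Born}
Q\Gamma=\frac12+\sum_{j=1}^{\infty}\frac{(-1)^j}{2^{j+1}\lambda^{2j}}\int_{\mathbb{R}^j}e^{-|\xi_1|-|\xi_1-\xi_2|-\ldots-|\xi_{j-1}-\xi_j|-|\xi_j|}\prod_{i=1}^jV\left(\zeta+\frac{\xi_i}{\lambda}\right)\dd^j\xi\,.
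\end{equation}
The $j$-th term is bounded by $(C\lambda^{-2})^j$ in $C^{s+1}$. One further derivative can be moved onto the exponential, at the cost of a factor $2\lambda$. The terms with $j\ge2$ therefore add up to $O_{s+2}(\lambda^{-3})$. They also add up to $\frac{3}{16}\lambda^{-4}V^2+O_s(\lambda^{-5})$, because for $j=2$ the exponential has integral $\frac32$.

The term with $j=1$ is $-\frac14\lambda^{-2}(V+\tilde{\mathcal{M}}V)$, where
\[
\tilde{\mathcal{M}}v(\zeta):=\int e^{-2|\xi|}\left(v\left(\zeta+\frac{\xi}{\lambda}\right)-v(\zeta)\right)\dd\xi\,.
\]
Two integrations by parts give $\tilde{\mathcal{M}}V=\frac14\lambda^{-2}(V_{\zeta\zeta}+\tilde{\mathcal{M}}V_{\zeta\zeta})$. Altogether,
\begin{equation}\label{almost}
Q\Gamma_2=-\frac{\tilde{\mathcal{M}}V}{4\lambda^2}+O_{s+2}(\lambda^{-3})\,,\qquad Q\Gamma_4=-\frac{\tilde{\mathcal{M}}V_{\zeta\zeta}}{16\lambda^4}+O_s(\lambda^{-5})\,.
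\end{equation}

\emph{Freezing the coefficients.} Let $m\in\{s,s+2\}$. Suppose that $f$ is bounded in $C^{m+1}$ and that the smooth functions $v$ and $w$ are bounded in $C^{m+\delta}$. We claim that
\begin{equation}\label{freeze}
\tilde{\mathcal{M}}(fw'+v)=f\,\mathcal{M}w'+O_m(\lambda^{-\delta})\,.
\end{equation}
For $v$ this follows from $\|v(\cdot+\epsilon)-v\|_m\le C|\epsilon|^{\delta}\|v\|_{m+\delta}$. For the other term a change of variables gives
\[
\tilde{\mathcal{M}}(fw')-f\mathcal{M}w'=\int E(x,\xi)\,w'\left(x+\frac{\xi}{\lambda}\right)\dd\xi\,,
\]
\[
E(x,\xi):=(af)\left(x+\frac{\xi}{\lambda}\right)\exp\left(-2|\xi|\int_0^1a\left(x+\frac{\theta\xi}{\lambda}\right)\dd\theta\right)-(af)(x)\,e^{-2|\xi|a(x)}\,.
\]
The kernel $E$ is continuous in $\xi$. Since $a$ has a positive lower bound and $a$, $f$ are bounded in $C^{m+1}$, we have $\|\partial_{\xi}E(\cdot,\xi)\|_m\le C\lambda^{-1}e^{-c|\xi|}$ for $\xi\neq0$. After an integration by parts the integral becomes
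\[
-\lambda\int\partial_{\xi}E(x,\xi)\left(w\left(x+\frac{\xi}{\lambda}\right)-w(x)\right)\dd\xi=O_m(\lambda^{-\delta})\,,
\]
which proves (\ref{freeze}). We apply it to (\ref{Vtop}), with $(m,w)=(s+2,\psi')$ and $(m,w)=(s,\psi''')$. Then (\ref{almost}) turns into (\ref{exp2}) and (\ref{exp4}).

\emph{Bounded $\lambda$.} In the remaining range $\frac12\le\lambda\le C$ we only need the errors to be bounded. By (\ref{interior}), $\Gamma=O_{s+2}(1)$. By (\ref{Vtop}), the term of $P_2$ containing $\psi''$ cancels in (\ref{exp2}) against the subtracted term in $\mathcal{M}\psi_{\chi}''$. The same happens for $\psi''''$ in (\ref{exp4}). What remains of $\mathcal{M}w'$, for $w=\psi_{\chi}'$ or $w=\psi_{\chi}'''$, is
\[
\int Qe^{-2Q|\xi|}w'(x+\xi)\dd\xi=\int2Q^2\,\mathrm{sgn}(\xi)e^{-2Q|\xi|}w(x+\xi)\dd\xi=O_m(\|w\|_m)\,.
\]
All other terms are bounded in the required norms. This completes the proof of Lemma \ref{Lem_modes}.

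\section{Proof of Lemma \ref{Lem_lin}}\label{App_lin}

On $|x-x_0|\le4$ the coordinates $x$ and $X/r(x_0)$ define uniformly equivalent H\"older norms up to order $s+3$. If $|x-x_0|\le1$ and $x'$ lies in the support of $1-\chi$, then the corresponding proper distances satisfy
\begin{equation}\label{far}
|X-X'|\ge c\rho_0\,,\qquad \rho(x')\le C|X-X'|\,,
\end{equation}
because $r$ is comparable to $\rho$ and $\partial_Xr$ is bounded.

\emph{Part 1.} We have $\partial_X^2(\chi v)=w''+3yw'+2(y'+y^2)w=:\tilde{w}$. Hence $\|\tilde{w}-w''\|_m\le C\|w\|_{m+1}$ for $m\in\{s,s+\delta\}$, which gives the first claim. The kernel of $\mathcal{L}$ and (\ref{far}) show that $\mathcal{L}((1-\chi)v)=O_s(\rho_0^{-7/4})$. For $\mathcal{L}(\chi v)=-\log(-\ell_*^2\partial_X^2)\tilde{w}$ we change variables in (\ref{deflog}):
\[
\log(-\ell_*^2\partial_X^2)\tilde{w}=\left(\log(-\partial_x^2)+\log\frac{\ell_*^2}{r^2}\right)\tilde{w}-\int\mathrm{sgn}(\xi)\,\Xi(x,\xi)\,\tilde{w}(x+\xi)\dd\xi\,,
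\]
where
\[
\Xi(x,\xi):=\frac{r(x+\xi)}{X(x+\xi)-X(x)}-\frac{1}{\xi}=\partial_{\xi}\log\int_0^1r(x+\theta\xi)\dd\theta\,.
\]
For $|\xi|\le5$ both $\Xi$ and $\partial_{\xi}\Xi$ are $O_s(1)$. Integrating the contribution of $w''$ by parts on each half-line shows that the last integral is $O_s(\|w\|_{s+1})$. In the other terms we may replace $\tilde{w}$ by $w''$, at the cost of $O_s(\|w\|_{s+1+\delta}\log\rho_0)$.

\emph{Part 2.} Let $K_i$ be the inverse Fourier transform of $1/L_i$. We claim that $K_i$ and $\partial_X^2K_i$ are finite measures, and that
\begin{equation}\label{decay}
|\partial_X^jK_i(X)|\le C_j|X|^{-2-j}\qquad\text{for }|X|\ge1\,.
\end{equation}
For $K_2$, which is a multiple of $e^{-|X|/\sqrt{\alpha\kappa}}$, this is clear. Let $\varphi$ be $1/L_1$ or $k^2/L_1$. Then $\varphi$ is even and continuous, and $\varphi$ and $k\partial_k\varphi$ vanish at infinity. Moreover, $\int_0^{\infty}k|\partial_k^2\varphi|\dd k<\infty$, because $\partial_k^2\varphi$ is $O(|\log k|)$ near zero and $O(k^{-2}\log^{-2}k)$ near infinity. As in P\'olya's criterion we write
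\[
\varphi(k)=\int_0^{\infty}(\partial_k^2\varphi)(\xi)\,(\xi-|k|)_+\dd\xi\,.
\]
The inverse Fourier transform of $(\xi-|k|)_+$ is a Fej\'er kernel with $L^1$ norm $\xi$, so that of $\varphi$ is integrable. Near zero the $j$-th derivative of $1/L_1-1$ is $O(|k|^{1-j})$, and near infinity that of $1/L_1$ is $O(|k|^{-2-j})$. A dyadic decomposition and integration by parts then give (\ref{decay}).

We define $(1+\mathcal{D})^{-1}f=v$ by
\begin{equation}\label{inverse}
v_2:=K_2*f_2\,,\qquad v_1:=K_1*(f_1-\kappa d\,\partial_X^2v_2)\,.
\end{equation}
The weight $(1+|X|)^{1/4}$ is integrable against $|K_i|$ and $|\partial_X^2K_i|$, and against the kernel of $\mathcal{L}$ away from the origin. Hence (\ref{inverse}) preserves bounds by multiples of this weight, and the continuity statements follow by dominated convergence. The identity $(1+\mathcal{D})v=f$ holds for compactly supported $f$ by Fourier transformation, and in general by continuity.

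\emph{Part 3.} By (\ref{inverse}) it suffices to estimate $K*f$ for $K\in\{K_i,\partial_X^2K_i\}$. In the coordinate $X/r(x_0)$ the function $\chi f$ has $C^s$ norm at most $C\log\rho_0$. Convolution with a finite measure increases this norm by at most its total variation. By (\ref{far}) and (\ref{decay}), the $j$-th derivative of $K*((1-\chi)f)$ in the same coordinate is bounded on $|x-x_0|\le1$ by
\[
C\rho_0^j\int_{c\rho_0}^{\infty}\xi^{-2-j}\log\xi\,\dd\xi\le C\rho_0^{-1}\log\rho_0\,.
\]
This completes the proof.

\end{document}
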